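\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Hel}{d_{\mathrm{H}}}
\newcommand{\KL}{d_{\mathrm{KL}}}
\newcommand{\Bern}{\mathrm{Bern}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\algbox}[1]{\begin{center}\fbox{\begin{minipage}{6.1in}#1\end{minipage}}\end{center}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Polynomial-Time Asymptotic Equivalence:\\ From Gaussian Hardness to Every Regular Model}
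\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Average-case reductions between statistical problems are usually built one model at a time, from special identities of the distributions involved. We show that a single pair of reductions serves all regular models, as soon as the number of samples $n$ exceeds the number of parameters $D$ by a polylogarithmic factor. Our results are as follows:
\begin{itemize}
\item Near a reference distribution, $n$ samples from a regular model are polynomial-time equivalent to one observation of the parameter in Gaussian noise with the same Fisher information. Both reductions lose only a $1+o(1)$ factor in the sample size. They need no prior, sparsity or symmetry, and use the model only through a sampler for the reference distribution and its score function. The range of $n$ is optimal up to logarithmic factors, even for inefficient reductions.
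\item As consequences, sparse PCA with any smooth noise is equivalent to a spiked Wigner model, and weakly coupled Ising models are equivalent to Gaussian matrix denoising. Weak-signal single-index and non-Gaussian component models of generative exponent $r$ are equivalent to tensor PCA of order $r$. Each equivalence holds with exact constants.
\end{itemize}
Thus Le Cam's Gaussian approximation preserves computational thresholds as well as statistical ones. In particular, weak forms of the planted clique conjecture give nearly tight lower bounds for highly sparse PCA in every smooth noise model, which answers a question of Brennan and Bresler in that regime. The proof uses no central limit theorem, and it applies in dimensions where the central limit theorem in total variation is false.
\end{abstract}

\section{Introduction}

Many high-dimensional problems appear to require much more data for efficient algorithms than for inefficient ones. The standard example is sparse principal component analysis. Given $n$ samples from $\N(0,I_d+\beta vv^\top)$ with a $k$-sparse unit vector $v$ and $k\ll\sqrt d$, detection is possible at $\beta\approx\sqrt{k/n}$, while known efficient tests need $\beta\approx k/\sqrt n$. Reductions from planted clique explain this gap \cite{BR13,GMZ17,BBH18,BB19}.

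Similar gaps occur in models that look quite different. The quadratic dependence on $k$ recurs in mixtures and in regression \cite{BB20}. The threshold $d^{r/2}$ of tensor PCA \cite{RM14} recurs in non-Gaussian component analysis \cite{DKS17} and in single-index models \cite{DPLB24}. Restricted classes of algorithms reproduce these coincidences through separate calculations. Reductions have explained some of them, again through separate constructions.

For statistical limits there is a general explanation. By Le Cam's theory \cite{LC86}, a regular model is locally equivalent to observing its parameter in Gaussian noise, so only the parameter set and the Fisher information matter. This suggests the following question.

\begin{question}
Does the computational complexity of a high-dimensional regular model also depend only on its parameter set and its Fisher information?
\end{question}

We prove that it does, in essentially the whole range of dimensions in which such a statement can hold.

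\subsection{Prior Reductions and the Limits of Gaussian Approximation}

The following reductions are the closest to ours.
\begin{itemize}
\item \textbf{Brennan--Bresler (2019).} The reduction in \cite{BB19} builds a Gaussian approximation to an empirical covariance matrix from planted clique and then recovers samples from it. The approximation needs $n\gg d^3$, and the recovery step needs rotational invariance. That paper asks whether its lower bounds hold in other noise models.
\item \textbf{Brennan--Bresler--Huleihel (2019) and Brennan--Bresler (2020).} Universality results for submatrix detection and for certain sparse mixtures appear in \cite{BBH19,BB20}. They rest on changes of measure applied entry by entry.
\item \textbf{Lou--Bresler--Pananjady (2024, 2025).} The kernels in \cite{LBP24,LBP25} transform a scalar observation with an unknown continuous parameter. They yield lower bounds for several regression and denoising problems.
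\item \textbf{Bresler--Harbuzova (2025).} The reduction in \cite{BH25} maps the Gaussian spiked covariance model to the spiked Wigner model by Gram--Schmidt orthogonalization. It gives an equivalence of the two models, at the level of exponents, in part of the parameter range.
\end{itemize}

A natural plan for a general model is to identify the Gaussian observation with the sample mean of the score. This plan meets two obstacles. First, the mean is not close to Gaussian in total variation when $D$ is large. For Gaussian covariance models $D\asymp d^2$, and the approximation fails when $n\ll D^{3/2}$ \cite{BDER16}. Second, the reverse map has to draw samples conditioned on their mean. Passing to a sufficient statistic can make an easy problem hard \cite{Mon15}, so this step cannot be taken for granted. Our reductions do not use the sample mean at all.

\subsection{Summary of Results and Structure of the Paper}

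\paragraph{An Equivalence for All Regular Models.}
Let $P_0$ be a distribution that can be sampled efficiently. Let $\{P_\theta\}$ be a family around $P_0$ whose score $\phi\in\R^D$ can be evaluated efficiently and is normalized to have identity covariance. Informally, call the family \emph{regular} if $\|\phi\|^2=\tilde O(D)$, linear functions of $\phi$ have bounded kurtosis, and $dP_\theta/dP_0=1+\ip{\theta}{\phi}+O(\|\theta\|^2)$.

\begin{theorem}[Informal Main Theorem]
For a regular family, suppose that $n\ge D\,\mathrm{polylog}(n)$ and $n\|\theta\|^4\to0$. Then there are polynomial-time maps in both directions between $P_\theta^{\otimes n}$ and $\N(\theta,I_D/n)$. They have vanishing total variation error, uniformly in $\theta$, and lose a factor $1+o(1)$ in $n$.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. It is non-asymptotic and involves no hardness assumption. The condition on $\theta$ includes the entire hard region for detection. Indeed, the norm of the Gaussian observation detects $\theta$ once $n\|\theta\|^2\gg\sqrt D$, and $n\|\theta\|^2\lesssim\sqrt D$ gives $n\|\theta\|^4\lesssim D/n$. Proposition~\ref{prop:opt} shows that the theorem is false when $n\log D=o(D)$.

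Since the maps do not depend on $\theta$, they transfer every algorithm and every lower bound, for any prior and for both testing and estimation. Since they lose no constant factor, they also transfer sharp thresholds.

\paragraph{Sparse PCA, Ising Models and Tensor PCA.}
Section~\ref{sec:apps} applies the theorem to three families.

\begin{theorem}[Informal Consequences]
\leavevmode
\begin{itemize}
\item If $n\ge d^2\,\mathrm{polylog}(n)$, the spiked model with smooth noise of Fisher information $F_1$ is equivalent to a spiked Wigner model with signal $\beta F_1\sqrt n$. Similarly, samples from an Ising model with weak couplings $A$ are equivalent to $\sqrt nA$ plus Gaussian noise.
\item Every single-index or non-Gaussian component model with generative exponent $r$ and sufficiently weak signal is equivalent to tensor PCA of order $r$.
\item If planted clique is hard for cliques of size $o(N^\alpha)$, then the known efficient tests for $k$-sparse PCA are optimal up to a logarithmic factor, in every smooth noise model, for $k=\tilde o(\min\{n^{\alpha/2},d^\alpha\})$. The same holds for detecting a ferromagnetic $k$-clique.
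\end{itemize}
\end{theorem}

The last item was proved in \cite{BB19} for Gaussian noise and $k=o(n^{\alpha/3})$. Sections~\ref{sec:form} and~\ref{sec:back} give definitions and background, and Section~\ref{sec:sub} develops three subroutines. Section~\ref{sec:red} states the reductions, and Section~\ref{sec:proof} proves the main theorem. Section~\ref{sec:disc} discusses its limits.

\subsection{Overview of Techniques}

We construct one random transcript that can be generated, up to a small error, from either kind of data.

\paragraph{Spending Gaussian information.}
One observation of $\N(\theta,I_D/m)$ can answer a sequence of adaptively chosen linear measurements $\N(\ip{v}{\theta},1)$ exactly. The only constraint is that the sum of the matrices $vv^\top$ stay below $mI_D$.

\paragraph{Rejection sampling with slowly revealed coins.}
To sample from $P_\theta$, we propose $x\sim P_0$ and accept it with probability about $ae^{t}$, where $t=\ip{\theta}{\phi(x)}$ and $a$ is tiny. We do not know $t$. Instead of tossing the acceptance coin at once, we reveal it gradually through Gaussian noise. To first order in $t$, each increment of this process is a linear measurement of $\theta$ along $\phi(x)$. Most proposals are rejected after very little information has been spent on them. The expected cost of a proposal is $a\,\phi(x)\phi(x)^\top$, so the cost of an accepted sample is its Fisher information. The total cost concentrates once $n\ge D\,\mathrm{polylog}(n)$.

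\paragraph{Running the transcript backwards.}
Given samples, we insert them as the accepted proposals and simulate the rest of the transcript. We then read it as a list of Gaussian measurements. Their total information is random, so their sum is not Gaussian. We use $o(n)$ further samples to complete the information to exactly $nI_D$, after which the sum is exactly Gaussian.

\subsection{Related Work on Asymptotic Equivalence}

Asymptotic equivalence with a growing number of parameters begins with Brown and Low \cite{BL96} and Nussbaum \cite{Nus96}. Constructive results include \cite{Car02,BCLZ04,Rei08}. These works use a partition or a basis adapted to a discrete or low-dimensional sample space, whereas our sample space is arbitrary. We are not aware of an earlier result with the generality and the dimension range of Theorem~\ref{thm:main}, even without a bound on running time.

Several of our ingredients have known antecedents. Gradual revelation through Gaussian noise is stochastic localization \cite{Eld13}. Martingale embeddings were used for central limit theorems in \cite{EMZ20} and for asymptotic equivalence in \cite{GN06}. Completing a random information to a deterministic one resembles the coupling in \cite{DR06}. Lemma~\ref{lem:bank} is an adaptive form of the Gaussian cloning and rotations of \cite{BBH18,BB20}, and Lemma~\ref{lem:lossy} is in the spirit of the rejection kernels of \cite{MW15,BBH18}.

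Universality in terms of Fisher information was predicted for low-rank matrix estimation in \cite{LKZ15}. Recent reductions among Gaussian models include \cite{BH26,NW26}. Our theorem is a way to carry results of that kind to models with samples.

\subsection{Notation}

We write $L=\log n$ and $\G_m(\theta)=\N(\theta,I_D/m)$. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for matrices. For finite measures, $\Hel(\mu,\nu)=\|\sqrt{d\mu}-\sqrt{d\nu}\|_{L^2}$. We put $\bar t=t\,\mathbf 1\{|t|\le1\}$. Constants $c$ and $C$ may change from line to line. They are absolute except in Section~\ref{sec:apps}, where they may depend on the fixed distributions that define a model.

\section{Problem Formulations}\label{sec:form}

Let $P_0$ be a distribution on a measurable space $\mathcal X$, with expectation $\E_0$.

\begin{definition}[Admissible Score]
A map $\phi:\mathcal X\to\R^D$ is \emph{$(n,B)$-admissible} if $\|\phi(x)\|\le B$ for all $x$ and $\|\E_0\phi\phi^\top-I_D\|\le1/n$.
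\end{definition}

Taking traces gives $D\le2B^2$. Unbounded scores are handled by truncation in Lemma~\ref{lem:check}.

\begin{definition}[Linearization Error]
For a distribution $P$ on $\mathcal X$ and $\theta\in\R^D$, put $t(x)=\ip{\theta}{\phi(x)}$ and define
\[
\delta_n(P,\theta)^2=n\left(\big\|\sqrt{dP}-(1+t/2)\sqrt{dP_0}\big\|_{L^2}^2+\E_0t^4\right).
\]
\end{definition}

The first term is the usual remainder for differentiability in quadratic mean. In regular families $\delta_n^2=O(n\|\theta\|^4)$.

\begin{definition}[Lossless Equivalence]
Let $\{P_\theta\}$ be indexed by a set $\Theta\subseteq\R^D$, where all of these may depend on $n$. We call $n$ samples \emph{losslessly equivalent} to $\G_n(\theta)$ if, for some $n_+=(1+o(1))n$, there are polynomial-time maps from $\G_{n_+}(\theta)$ to $P_\theta^{\otimes n}$ and from $P_\theta^{\otimes n_+}$ to $\G_n(\theta)$ whose total variation errors tend to zero uniformly over $\Theta$.
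\end{definition}

Composing with these maps changes the risk of any procedure by $o(1)$, for every bounded loss and every $\theta\in\Theta$. It adds only a polynomial to the running time.

\section{Background on Reductions and Concentration}\label{sec:back}

As in \cite{BB19}, algorithms use exact real arithmetic and can sample Gaussian and Bernoulli variables. Sampling from $P_0$ and evaluating $\phi$ are assumed to take polynomial time.

For probability measures, $\TV\le\Hel$ and $\Hel^2\le\KL\le\chi^2$. Moreover, $\Hel^2$ is subadditive over products, and all of these distances obey data processing. We also use the matrix Chernoff bound.

\begin{fact}[\cite{Tro12}]\label{fact:chernoff}
Let $J$ be a sum of independent positive semidefinite $D\times D$ matrices, each of norm at most $R$. Let $\mu_-$ and $\mu_+$ be the extreme eigenvalues of $\E J$. For $s\in[0,1]$,
\[
\Pr[\lambda_{\min}(J)\le(1-s)\mu_-]\le De^{-s^2\mu_-/2R},\qquad
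\Pr[\lambda_{\max}(J)\ge(1+s)\mu_+]\le De^{-s^2\mu_+/3R}.
\]
\end{fact}

In Sections~\ref{sec:sub}--\ref{sec:proof}, $\phi$ is $(n,B)$-admissible and $P,\theta$ are fixed. We write $\delta=\delta_n(P,\theta)$ and $\varepsilon=\delta/\sqrt n$. We assume $\delta\le1$, since the bounds are otherwise trivial. The inequality $|e^{\bar t/2}-1-t/2|\le t^2$ holds for all real $t$. It follows that
\begin{equation}\label{eq:tilt}
\Hel(e^{\bar t}P_0,P)\le2\varepsilon,
\end{equation}
where $e^{\bar t}P_0$ is the unnormalized measure with density $e^{\bar t(x)}$ relative to $P_0$.

\section{Gaussian Measurements and Slowly Revealed Coins}\label{sec:sub}

\subsection{Adaptive Measurements}

A \emph{measurement protocol} is a randomized algorithm that makes a bounded number of measurements. At step $k$ it chooses $v_k\in\R^D$, using its past, and receives $z_k\sim\N(\ip{v_k}{\theta},1)$ with fresh noise. Its \emph{information} after $k$ steps is $J_k=\sum_{j\le k}v_jv_j^\top$.

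\begin{lemma}[Spending and Collecting Information]\label{lem:bank}
\leavevmode
\begin{enumerate}
\item Given one draw from $\G_m(\theta)$, we can answer the measurements of any protocol with exactly the correct law for as long as $J_k\prec mI_D$. Each answer takes $O(D^3)$ operations.
\item If the final information of a protocol is $mI_D$ almost surely, then $m^{-1}\sum_kv_kz_k\sim\G_m(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we maintain a vector $S$ whose law, conditional on the protocol's past, is $\N(\Lambda\theta,\Lambda)$ with $\Lambda=mI_D-J_k$. Initially $S$ is $m$ times the input. Given $v$ with $vv^\top\prec\Lambda$, draw $\xi\sim\N(0,1)$ and set
\[
z=v^\top\Lambda^{-1}S+\sqrt{1-v^\top\Lambda^{-1}v}\;\xi,\qquad S'=S-zv.
\]
Then $z\sim\N(\ip v\theta,1)$ and $\mathrm{Cov}(S,z)=v$. Hence $S'$ and $z$ are jointly Gaussian and uncorrelated, and $S'\sim\N(\Lambda'\theta,\Lambda')$ with $\Lambda'=\Lambda-vv^\top$. This completes the induction.

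For (2), fix $u\in\R^D$. The process
\[
\exp\Big(i\sum_{j\le k}\ip u{v_j}\big(z_j-\ip{v_j}\theta\big)+\tfrac12u^\top J_ku\Big)
\]
is a bounded martingale. Its final expectation is $1$, so $\sum_kv_kz_k-m\theta$ has characteristic function $e^{-m\|u\|^2/2}$.
\end{proof}

\subsection{Revealing a Coin Through Gaussian Noise}

Fix
\[
a=n^{-2},\qquad h=n^{-6},\qquad T=\lceil80L\rceil,\qquad M=T/h.
\]
Let $\varsigma(u)=1/(1+e^{-u})$. For a path $y\in\R^M$, define
\[
u_k=\log\frac a{1-a}+\sum_{j\le k}\Big(y_j-\frac h2\Big),\qquad w_k=\varsigma(u_k),\qquad \omega_k=w_k(1-w_k),\qquad q=h\sum_{k=0}^{M-1}\omega_k^2 .
\]
Note that $q\le T/16$. We compare two laws for a pair $(y,b)\in\R^M\times\{0,1\}$.
\begin{itemize}
\item Under $\mathsf A_s$, where $|s|\le1$, first draw $b\sim\Bern(a_s)$ with $a_s=\varsigma(u_0+s)$. Then draw $y_1,\dots,y_M$ independently from $\N(hb,h)$. By Bayes' rule, $\Pr[b=1\mid y_1,\dots,y_k]=\varsigma(u_k+s)$.
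\item Under $\mathsf B_t$, where $t\in\R$, successively draw $z_k\sim\N(\sqrt h\,\omega_{k-1}t,1)$ and set $y_k=hw_{k-1}+\sqrt h\,z_k$. Finally draw $b\sim\Bern(w_M)$.
\end{itemize}
The second law depends on $t$ only through linear Gaussian measurements.

\begin{lemma}[Coins as Measurements]\label{lem:coin}
For all $|s|\le1$ and $t\in\R$,
\[
\E_{\mathsf A_s}q=a\big(1+O(|s|+1/n)\big)\qquad\text{and}\qquad
\KL(\mathsf A_{\bar t}\,\|\,\mathsf B_t)\le C(at^4+n^{-5}).
\]
\end{lemma}

\begin{proof}
First work under $\mathsf A_0$, where $w_k$ is a martingale. Let $p_0$ and $p_1$ be the densities of $\N(0,h)$ and $\N(h,h)$. Condition on the first $k-1$ increments, and write $w=w_{k-1}$, $\omega=\omega_{k-1}$ and $p=(1-w)p_0+wp_1$. Then $w_k-w=\omega\,(p_1-p_0)(y_k)/p(y_k)$. The conditional variance of $w_k$ is therefore $\omega^2\int(p_1-p_0)^2/p$, and
\[
\frac h{1+h}\le\int\frac{(p_1-p_0)^2}p\le e^h-1 .
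\]
The upper bound follows from $1/p\le(1-w)/p_0+w/p_1$. The lower bound follows from Cauchy--Schwarz, because $\int(y-hw)(p_1-p_0)\,dy=h$ and $p$ has variance at most $h(1+h)$. Summing over $k$ gives
\[
\E q=(1+O(h))\,\mathrm{Var}(w_M)=(1+O(h))\big(a(1-a)-\E\omega_M\big).
\]
The Hellinger affinity of $p_0^{\otimes M}$ and $p_1^{\otimes M}$ is $e^{-T/8}$. Hence
\[
\E\omega_M\le\E\sqrt{\omega_M}=\sqrt{a(1-a)}\,e^{-T/8}\le n^{-10}.
\]
This proves the first claim for $s=0$. The density of $\mathsf A_s$ relative to $\mathsf A_0$ lies in $[e^{-|s|},e^{|s|}]$. So the first claim holds for all $|s|\le1$, and also $\E_{\mathsf A_s}\omega_M\le en^{-10}$.

For the second claim, apply the chain rule in the order $y_1,\dots,y_M,b$. Given the past, put $w'=\varsigma(u_{k-1}+\bar t)$. Under $\mathsf A_{\bar t}$ the increment $y_k$ has density $p'=(1-w')p_0+w'p_1$, whose mean is $hw'$. Under $\mathsf B_t$ it has law $\N(h(w+t\omega),h)$. The divergence between these laws equals
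\[
\KL\big(p'\,\|\,\N(hw',h)\big)+\frac h2(w'-w-t\omega)^2 .
\]
Let $b'$ and $b''$ be independent $\Bern(w')$ variables. The first term is at most the $\chi^2$ divergence, which is
\[
\E e^{h(b'-w')(b''-w')}-1\le h^2 .
\]
For the second term, we have $|\varsigma''|\le\varsigma'$, and so $\varsigma'(u+s)\le e\,\varsigma'(u)$ for $|s|\le1$. Taylor's theorem when $|t|\le1$, and the identity $w'=w$ when $|t|>1$, give $|w'-w-t\omega|\le2t^2\omega$. The increments thus contribute at most $hT+2t^4\,\E_{\mathsf A_{\bar t}}q$.

The final bit contributes at most the expectation of $(\varsigma(u_M+\bar t)-w_M)^2/\omega_M\le e^2\omega_M$. Adding the contributions proves the lemma.
\end{proof}

\subsection{A Lossy Map from Samples to Gaussians}

The next lemma loses a logarithmic factor. We will apply it to only $o(n)$ of the samples.

\begin{lemma}[Lossy Gaussianization]\label{lem:lossy}
Let $48B^2L\le n_1\le n$. There is a polynomial-time map, not depending on $P$ or $\theta$, that takes $P^{\otimes n_1}$ to within $C(\delta+n^{-1/2})$ of $\G_{n_1/(384L)}(\theta)$ in total variation.
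\end{lemma}

\begin{proof}
Let $\kappa=(16L)^{-1/2}$ and $\hat z=z\mathbf 1\{|z|\le1/\kappa\}$, and let $\varphi$ be the standard normal density. Repeat the following $n_1$ times. Draw a uniform sign $b$. Take $x$ to be a fresh input sample if $b=1$, and draw $x\sim P_0$ otherwise. Then draw $z$ with density $\varphi(z)(1+b\kappa\hat z)$. This is done by drawing a standard normal $z$, keeping it with probability $(1+b\kappa\hat z)/2$ and otherwise negating it.

We compare $(x,z)$ with the ideal pair in which $x\sim(P+P_0)/2$ and $z\mid x\sim\N(\kappa t(x)/2,1)$. By \eqref{eq:tilt}, replacing $P$ with $e^{\bar t}P_0$ moves each of the two joint laws by at most $2\varepsilon$ in $\Hel$. After this replacement both have $x$-marginal $\frac12(1+e^{\bar t})P_0\le2P_0$. The actual conditional density of $z$ becomes $\varphi(z)(1+s\kappa\hat z)$ with $s=\tanh(\bar t/2)$. In $L^2(\varphi)$ we have
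\[
\sqrt{1+s\kappa\hat z}=1+\frac{s\kappa\hat z}2+O(s^2),\qquad
\sqrt{\frac{\varphi(z-u)}{\varphi(z)}}=1+\frac{uz}2+O(u^2).
\]
The second expansion holds for all real $u$, because the second derivative of $u\mapsto\sqrt{\varphi(\cdot-u)}$ has constant $L^2$ norm. Also $|s-t/2|\le t^2$ and $\|z-\hat z\|_{L^2(\varphi)}\le Cn^{-2}$. The two conditional laws are therefore within $C(t^2+n^{-2})$ in $\Hel$, and the two joint laws are within $C(\varepsilon+n^{-2})$. Over $n_1$ repetitions the total variation error is at most $C(\delta+n^{-1/2})$.

Under the ideal law and conditional on the points $x_j$, the $z_j$ are independent measurements along the vectors $\kappa\phi(x_j)/2$. Let $J'$ be their information. The second moment matrix of $\phi$ under $(P+P_0)/2$ is at least $I_D/3$. Fact~\ref{fact:chernoff} with $s=1/2$ gives
\[
J'\succeq\frac{\kappa^2n_1}{24}I_D=\frac{n_1}{384L}I_D
\]
with probability at least $1-1/n$. On this event the least squares estimate has conditional law $\N(\theta,J'^{-1})$. Adding independent noise with covariance $(384L/n_1)I_D-J'^{-1}$ finishes the proof.
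\end{proof}

\section{Lossless Reductions Between Samples and Gaussians}\label{sec:red}

Define
\[
\eta=\Big(\frac{B^2L^2}n\Big)^{1/4},\qquad \gamma=\eta L=\Big(\frac{B^2\log^6n}n\Big)^{1/4}.
\]
Let $C_0$ be the absolute constant from Proposition~\ref{prop:info} below. In each round of the following algorithms, $w_k$ and $\omega_k$ are computed from the path of that round. If a step cannot be carried out, the algorithm returns an arbitrary output.

\algbox{
\textbf{Algorithm} \textsc{Gaussian-to-Samples}

\textit{Input}: $Y\in\R^D$, with precision $n_+$. Set $m=(1+\eta)n$ and $\ell=\lceil m/a\rceil$.
\begin{enumerate}
\item \textit{Propose and Reveal}: For $j=1,\dots,\ell$, draw $x_j\sim P_0$. For $k=1,\dots,M$, use $Y$ and Lemma~\ref{lem:bank} to obtain a measurement $z_{jk}$ along $v_{jk}=\sqrt h\,\omega_{k-1}\phi(x_j)$, and set $y_{jk}=hw_{k-1}+\sqrt h\,z_{jk}$. Then draw $b_j\sim\Bern(w_M)$.
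\item \textit{Accept}: Output the first $n$ points $x_j$ with $b_j=1$.
\end{enumerate}
\textbf{Algorithm} \textsc{Samples-to-Gaussian}

\textit{Input}: $n_+$ samples. Set $m=(1-(C_0+1)\eta)n$, $\ell=\lceil m/a\rceil$ and $m_1=(2C_0+2)\eta n$.
\begin{enumerate}
\item \textit{Embed}: For $j=1,\dots,\ell$, draw $b_j\sim\Bern(a)$. If $b_j=1$, let $x_j$ be the next of the first $n$ samples. Otherwise draw $x_j\sim P_0$. Draw $y_{j1},\dots,y_{jM}$ independently from $\N(hb_j,h)$.
\item \textit{Read Measurements}: Set $v_{jk}=\sqrt h\,\omega_{k-1}\phi(x_j)$, $z_{jk}=(y_{jk}-hw_{k-1})/\sqrt h$ and $J=\sum_{j,k}v_{jk}v_{jk}^\top$.
\item \textit{Complete the Information}: Apply Lemma~\ref{lem:lossy} to $\lceil384Lm_1\rceil$ further samples. Use its output and Lemma~\ref{lem:bank} to obtain measurements $z'_i$ along the columns $v'_i$ of $(nI_D-J)^{1/2}$.
\item \textit{Output}: Return $n^{-1}\big(\sum_{j,k}z_{jk}v_{jk}+\sum_iz'_iv'_i\big)$.
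\end{enumerate}
}

\begin{theorem}[Polynomial-Time Asymptotic Equivalence]\label{thm:main}
There are absolute constants $c,C>0$ for which the following holds. Let $n\ge3$, let $\phi$ be $(n,B)$-admissible, and suppose that $\gamma\le c$. Put $n_+=\lceil(1+C\gamma)n\rceil$. Both algorithms run in $\mathrm{poly}(n)$ time. For every distribution $P$ on $\mathcal X$ and every $\theta\in\R^D$,
\begin{align*}
\TV\big(\textsc{Gaussian-to-Samples}(\G_{n_+}(\theta)),\ P^{\otimes n}\big)&\le C\big(\delta_n(P,\theta)+n^{-1/2}\big),\\
\TV\big(\textsc{Samples-to-Gaussian}(P^{\otimes n_+}),\ \G_n(\theta)\big)&\le C\big(\delta_n(P,\theta)+n^{-1/2}\big).
\end{align*}
In particular, $n$ samples from $\{P_\theta\}$ are losslessly equivalent to $\G_n(\theta)$ whenever $n\gg B^2\log^6n$ and $\sup_\theta\delta_n(P_\theta,\theta)\to0$.
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

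Taking $c$ small ensures that $n$ is large, that $D\le n$, and that $(2n)^{-1/4}\le\eta\le c$. Fix $m\in[n/2,2n]$ and $\ell=\lceil m/a\rceil$. A \emph{transcript} consists of $\ell$ rounds $(x_j,y_j,b_j)$. We consider three laws, each with independent and identically distributed rounds:
\begin{itemize}
\item $\mathbf A$: draw $x\sim P_0$ and then $(y,b)\sim\mathsf A_{\bar t(x)}$.
\item $\mathbf B$: draw $x\sim P_0$ and then $(y,b)\sim\mathsf B_{t(x)}$.
\item $\mathbf C$: draw $b\sim\Bern(a)$, then $x\sim P$ if $b=1$ and $x\sim P_0$ if $b=0$, and independently $y\sim\N(hb,h)^{\otimes M}$.
\end{itemize}
The law $\mathbf B$ is generated by a measurement protocol, with the vectors $v_{jk}$ and responses $z_{jk}$ of Section~\ref{sec:red}. The law $\mathbf C$ is generated from samples of $P$. The law $\mathbf A$ serves to connect them.

\begin{proposition}[The Transcripts Agree]\label{prop:agree}
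Any two of $\mathbf A$, $\mathbf B$ and $\mathbf C$ are within $C(\delta+n^{-1/2})$ in total variation.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:coin} and $\ell=O(n^3)$,
\[
\KL(\mathbf A\,\|\,\mathbf B)\le C\ell\,(a\,\E_0t^4+n^{-5})\le C(\delta^2+1/n).
\]
Under both $\mathbf A$ and $\mathbf C$, the path given $(x,b)$ has law $\N(hb,h)^{\otimes M}$. It therefore suffices to compare the laws of $(x,b)$. Their squared Hellinger distance in one round is
\[
\Hel^2\big(a_{\bar t}P_0,\;aP\big)+\Hel^2\big((1-a_{\bar t})P_0,\;(1-a)P_0\big).
\]
We have $a_s=ae^s(1+O(a))$ for $|s|\le1$. By \eqref{eq:tilt}, the first term is at most $Ca(\varepsilon+a)^2$. The second is at most $Ca^2$. Summing over rounds gives $\Hel^2(\mathbf A,\mathbf C)\le C(\delta^2+1/n)$.
\end{proof}

The information of a transcript is $J=\sum_jq_j\,\phi(x_j)\phi(x_j)^\top$, where $q_j$ is the value of $q$ on the path $y_j$.

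\begin{proposition}[The Information Concentrates]\label{prop:info}
There is an absolute constant $C_0$ such that, under $\mathbf A$, the event $\mathcal E=\{\|J-mI_D\|\le C_0\eta n\}$ has probability at least $1-1/n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:coin}, $\E[q\mid x]=a(1+O(|t(x)|+1/n))$. For a unit vector $u$, H\"older's inequality and $\E_0t^4\le1/n$ give
\[
\E_0\big[|t|\ip u\phi^2\big]\le(\E_0t^4)^{1/4}\big(\E_0|\ip u\phi|^{8/3}\big)^{3/4}\le n^{-1/4}(2B^{2/3})^{3/4}\le2\eta .
\]
Hence $\|\E J-mI_D\|\le C\eta n$, and in particular $\E J\succeq(n/4)I_D$. The summands of $J$ are independent, with norm at most $TB^2/16\le6LB^2$. Apply Fact~\ref{fact:chernoff} with $s=\eta$. Each of the two failure probabilities is at most
\[
D\exp\Big(-\frac{\eta^2n}{72LB^2}\Big)=D\exp\Big(-\frac L{72\eta^2}\Big)\le n^{-2}.\qedhere
\]
\end{proof}

Write $\Delta=\delta+n^{-1/2}$. By the two propositions, $\mathcal E$ has probability $1-O(\Delta)$ under all three laws. Under $\mathbf C$, the number $\nu=\sum_jb_j$ is binomial with mean $m+O(a)$. Chebyshev's inequality gives
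\begin{equation}\label{eq:count}
\Pr[|\nu-m|>\eta n]=O\Big(\frac1{\eta^2n}\Big)=O(n^{-1/2}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each algorithm performs $\ell M=O(n^9L)$ steps of polynomial cost.

\emph{From the Gaussian observation to samples.} Here $m=(1+\eta)n$. For large $C$, the event $\mathcal E$ implies $J\prec n_+I_D$. The information only increases during a protocol. By Lemma~\ref{lem:bank}(1), the transcript of Step 1 can therefore be coupled to equal a $\mathbf B$-transcript whenever the latter lies in $\mathcal E$. So it is within $O(\Delta)$ of $\mathbf B$, and hence of $\mathbf C$. Under $\mathbf C$, conditional on all the bits $b_j$, the points with $b_j=1$ are independent draws from $P$. By \eqref{eq:count}, there are at least $n$ of them with probability $1-O(n^{-1/2})$. This proves the first bound.

\emph{From samples to the Gaussian observation.} Here $m=(1-(C_0+1)\eta)n$. By \eqref{eq:count}, Step 1 needs at most $n$ samples with probability $1-O(n^{-1/2})$. Its transcript is thus within $O(\Delta)$ of $\mathbf C$, and hence of $\mathbf B$.

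Step 3 uses $n_1=\lceil384Lm_1\rceil=O(\gamma n)$ other samples, which are available for large $C$. For small $c$ we have $n_1\le n$. We also have $n_1\ge48B^2L$, since $\eta n=B^2L^2/\eta^3$. Lemma~\ref{lem:lossy} therefore applies. At a cost of $O(\Delta)$, we may assume that the algorithm has an exact $\mathbf B$-transcript and an independent exact draw from $\G_{m_2}(\theta)$, where $m_2=n_1/(384L)\ge m_1$.

Consider the following ideal protocol. It generates $\mathbf B$, but stops before any measurement that would violate $J_k\preceq nI_D$. It then measures along the columns of the square root of the remaining information. Its final information is always $nI_D$. By Lemma~\ref{lem:bank}(2), its normalized sum has law exactly $\G_n(\theta)$.

On $\mathcal E$ we have $0\preceq nI_D-J\prec m_1I_D$. Thus the ideal protocol does not stop early, and Lemma~\ref{lem:bank}(1) answers all of the measurements in Step 3 exactly. The algorithm and the ideal protocol can therefore be coupled to agree on $\mathcal E$. This proves the second bound.
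\end{proof}

\section{Equivalences and Lower Bounds for Specific Models}\label{sec:apps}

\subsection{Verifying the Hypotheses}

\begin{lemma}\label{lem:check}
Suppose that $\phi^0:\mathcal X\to\R^D$ satisfies $\E_0\phi^0\phi^{0\top}=I_D$ and $\E_0[\|\phi^0\|^2\mathbf 1\{\|\phi^0\|>B\}]\le n^{-2}$. Suppose that $dP/dP_0=1+t^0+R$, where $t^0=\ip\theta{\phi^0}$ and $\|\theta\|\le1$. Then $\phi=\phi^0\mathbf 1\{\|\phi^0\|\le B\}$ is $(n,B)$-admissible, and
\[
\delta_n(P,\theta)^2\le Cn\big(\E_0R^2+\E_0(t^0)^4\big)+C/n .
\]
\end{lemma}

\begin{proof}
Truncation changes the second moment matrix by at most $n^{-2}$. It changes $t^0$ by at most $1/n$ in $L^2(P_0)$, and it does not increase $|t^0|$. It remains to note that
\[
\big|\sqrt{1+t^0+R}-1-t^0/2\big|\le C\big(|R|+(t^0)^2\big).
\]
For $|t^0|\le1/2$ this follows by comparison with $\sqrt{1+t^0}$. For $|t^0|>1/2$ it follows from $\sqrt u\le1+u$.
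\end{proof}

\subsection{Sparse PCA in General Noise}

Call a fixed density $f=e^{-\psi}$ on $\R$ \emph{smooth} if $\psi\in C^4$ has bounded derivatives of orders $2$, $3$ and $4$. We assume that $f$ can be sampled and that $\psi'$ and $\psi''$ can be evaluated. Gaussian, logistic and Student densities are smooth. Put $F_1=\int f'^2/f$ and $F_2=\int f''^2/f$.

Let $Z$ be a fixed symmetric sub-Gaussian variable with unit variance. The \emph{spiked model with noise $f$} has samples
\[
X=\sqrt\beta\,Zv+\xi,\qquad \xi\sim f^{\otimes d},\qquad \|v\|=1,
\]
where $Z$ and $\xi$ are independent. Gaussian $Z$ and $f$ give the spiked covariance model.

\begin{corollary}[Universality of Sparse PCA]\label{cor:pca}
Let $n\gg d^2\log^8n$. Uniformly over unit vectors $v$ and over $\lambda=\beta F_1\sqrt n=o(n^{1/4})$, $n$ samples from the spiked model with noise $f$ are losslessly equivalent to
\[
\lambda vv^\top+W .
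\]
Here $W$ is symmetric with independent Gaussian entries on and above the diagonal. Their variance is $1$ off the diagonal and $4F_1^2/F_2$ on it.
\end{corollary}

\begin{proof}
Let $P_0=f^{\otimes d}$ and $g=\psi'$. Boundedness of $\psi''$ gives
\[
1=\E_0e^{\psi(x_1)-\psi(x_1-s)}\ge e^{-Cs^2}\,\E_0e^{sg(x_1)}
\]
for all real $s$. Thus $g(x_1)$ is centered and sub-Gaussian, and so is $V=\sum_iv_ig(x_i)$.

The likelihood ratio for a shift by $sv$ is $\Lambda(s)=e^{U(s)}$, where $U(s)=\sum_i[\psi(x_i)-\psi(x_i-sv_i)]$. We have $U(0)=0$ and $U'(0)=V$. The derivatives of $U$ of orders $2$, $3$ and $4$ are bounded, because $\sum_i|v_i|^j\le1$ for $j\ge2$. Hence
\[
\sup_{|s'|\le|s|}|\Lambda^{(4)}(s')|\le C(1+|V|+|s|)^4e^{|s||V|+Cs^2},
\]
and the right side has $L^2(P_0)$ norm at most $Ce^{Cs^2}$. Expand $\Lambda(\sqrt\beta Z)$ to third order and average over $Z$. The odd terms vanish. For small $\beta$ we obtain $dP/dP_0=1+t^0+R$, where $\|R\|_{L^2}\le C\beta^2$ and
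\[
t^0=\frac\beta2\Lambda''(0)=\beta\sum_{i<j}v_iv_j\,g(x_i)g(x_j)+\frac\beta2\sum_iv_i^2\,\frac{f''}f(x_i).
\]
Since $\Lambda''(0)=V^2+O(1)$, we also have $\E_0(t^0)^4\le C\beta^4$.

Take $\phi^0$ to have coordinates $g(x_i)g(x_j)/F_1$ for $i<j$ and $(f''/f)(x_i)/\sqrt{F_2}$ for each $i$. These are orthonormal, because $g$ and $f''/f=g^2-\psi''$ are centered. The corresponding parameter is
\begin{equation}\label{eq:theta}
\theta_{ij}=\beta F_1v_iv_j\quad(i<j),\qquad \theta_{ii}=\tfrac12\beta\sqrt{F_2}\,v_i^2 .
\end{equation}
Outside an event of probability $n^{-20}$, all of the $|g(x_i)|$ are at most $C\sqrt L$. By Cauchy--Schwarz, Lemma~\ref{lem:check} applies with $B=CdL$. It gives $\delta_n^2\le C(\lambda^4+1)/n$. Theorem~\ref{thm:main} and a rescaling of the coordinates finish the proof.
\end{proof}

The range of $\lambda$ includes the spectral threshold $\lambda=\sqrt d$. For Gaussian noise, $F_1=1$ and $F_2=2$, so $W$ is a \textsc{goe} matrix.

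\subsection{Ising Models}

For $A=(A_{ij})_{i<j}$, let $P_A(x)\propto\exp(\sum_{i<j}A_{ij}x_ix_j)$ on $\{-1,1\}^d$.

\begin{corollary}[Ising Models and Matrix Denoising]\label{cor:ising}
Let $n\gg d^2\log^6n$. Uniformly over $\sum_{i<j}A_{ij}^2=o(n^{-1/2})$, $n$ samples from $P_A$ are losslessly equivalent to independent observations $\N(\sqrt nA_{ij},1)$ for $i<j$.
\end{corollary}

\begin{proof}
Take $P_0$ uniform, $\phi=(x_ix_j)_{i<j}$, $B^2=\binom d2$ and $\theta=A$. Hypercontractivity gives $\|t\|_{L^p}\le(p-1)\|\theta\|$ for $p\ge2$. Summing the exponential series shows that, for small $\|\theta\|$,
\[
\frac{dP_A}{dP_0}=\frac{e^t}{\E_0e^t}=1+t+R,\qquad \|R\|_{L^2}\le C\|\theta\|^2 .
\]
Now apply Lemma~\ref{lem:check} and Theorem~\ref{thm:main}.
\end{proof}

\subsection{Single-Index Models, Non-Gaussian Components and Tensor PCA}

Fix a pair of random variables $(Z,y)$ with $Z$ sub-Gaussian. Given a unit vector $v$ and $\beta\in[0,1)$, we observe samples $(X,y)$. The component of $X$ orthogonal to $v$ is an independent standard Gaussian, and
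\[
\ip Xv=\beta Z+\sqrt{1-\beta^2}\,\xi
\]
for an independent $\xi\sim\N(0,1)$. If $Z$ is standard normal, this is a single-index model in which the label $y$ depends on a noisy copy of $\ip Xv$. If $y$ is constant, it is non-Gaussian component analysis.

Let $h_j$ be the normalized Hermite polynomials, and put $\zeta_j(y)=\E[h_j(Z)\mid y]$. Following \cite{DPLB24}, the \emph{generative exponent} is the least $r\ge1$ with $\zeta_r\ne0$. We assume that $r$ is finite, that $y$ can be sampled, and that $\zeta_r$ can be evaluated.

\begin{corollary}[Equivalence with Tensor PCA]\label{cor:tensor}
Put $\sigma=\sqrt n\,\beta^r\|\zeta_r\|_{L^2}$. Suppose that $n\gg d^r\log^{2r+6}n$ and $\sigma\beta\to0$. Then, uniformly in $v$, $n$ samples are losslessly equivalent to $\sigma v^{\otimes r}+W$, where $W$ has independent $\N(0,1)$ entries.
\end{corollary}

\begin{proof}
Let $P_0$ be the law with $\beta=0$. The identity $\sqrt{j!}\,h_j(z)=\E(z+i\xi)^j$ gives $\|\zeta_j\|_{L^2}\le C^j$. It also gives $\|\zeta_r\|_{L^p}\le(Cp)^{r/2}$. The hypotheses force $\beta\to0$. By Mehler's formula,
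\[
\frac{dP}{dP_0}(x,y)=1+\sum_{j\ge r}\beta^j\zeta_j(y)\,h_j(\ip xv)\qquad\text{in }L^2(P_0).
\]
Write $h_r(\ip xv)=\ip{v^{\otimes r}}{H_r(x)}$. The Hermite tensor $H_r(x)$ has identity covariance on the space of symmetric tensors. Take
\[
\phi^0=\frac{\zeta_r(y)}{\|\zeta_r\|_{L^2}}H_r(x),\qquad \theta=\beta^r\|\zeta_r\|_{L^2}\,v^{\otimes r}.
\]
Then $\|R\|_{L^2}\le C\beta^{r+1}$ and $\E_0(t^0)^4\le C\beta^{4r}$. Outside an event of probability $n^{-20}$, both $|\zeta_r(y)|$ and all coordinates of $H_r(x)$ are at most $CL^{r/2}$. So Lemma~\ref{lem:check} applies with $B^2=Cd^rL^{2r}$, and it gives $\delta_n^2\le C(\sigma^2\beta^2+1/n)$.

Theorem~\ref{thm:main} yields equivalence with the symmetric part of $\sigma v^{\otimes r}+W$. The remaining part is independent noise, which can be added or discarded.
\end{proof}

The conjectured threshold for tensor PCA is $\sigma\approx d^{r/4}$. For $r\ge2$ and $\beta\le d^{-r/4-\epsilon}$ with $\epsilon>0$ fixed and $\beta^{-1}\le\mathrm{poly}(d)$, the corollary applies at this threshold. In that range, the sample complexity $d^{r/2}\beta^{-2r}$ can be improved by a polynomial factor for one such model if and only if it can be improved for tensor PCA.

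\subsection{Strong Lower Bounds from Weak Planted Clique Assumptions}

Let $\textsc{pc}(N,k)$ be the problem of distinguishing $G(N,1/2)$ from the same graph with a planted $k$-clique. Call a testing problem \emph{hard} if every randomized polynomial-time test has Type I$+$II error at least $1-o(1)$. We use the following reduction.

\begin{fact}[{\cite[Section 4]{BB19}}]\label{fact:pc}
Let $k=o(\sqrt N)$ and $\mu=c/\sqrt{\log N}$. For some $N'=\Theta(N)$, there is a polynomial-time map from $\textsc{pc}(N,k)$, with total variation error $o(1)$ under both hypotheses, to testing $W$ against $\mu\mathbf 1_S\mathbf 1_S^\top+W$. Here $W$ is an $N'\times N'$ matrix with independent $\N(0,1)$ entries, and $S$ is a uniform $k$-subset of $[N']$.
\end{fact}

\begin{corollary}[Universal Lower Bounds]\label{cor:pc}
Fix $\alpha\in(0,1/2]$, and assume that $\textsc{pc}(N,k)$ is hard whenever $k=o(N^\alpha)$. Suppose that $n,d\le\mathrm{poly}(k)$ and
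\[
k^{1/\alpha}=o\big(\min\{d,\ \sqrt n/\log^4n\}\big).
\]
Let $S$ be a uniform $k$-subset of $[d]$. For a sufficiently small constant $c$, each of the following is hard to distinguish from its $\beta=0$ version using $n$ samples:
\begin{enumerate}
\item the spiked model with any smooth noise, with $v=\mathbf 1_S/\sqrt k$ and $\beta\le ck/\sqrt{n\log n}$;
\item the Ising model with $A_{ij}=\beta\,\mathbf 1\{i,j\in S\}$ and $0\le\beta\le c/\sqrt{n\log n}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $N$ with $k^{1/\alpha}\ll N\ll\min\{d,\sqrt n/\log^4n\}$, and apply Fact~\ref{fact:pc}. Consider either model in dimension $N'$. By \eqref{eq:theta} in the first case, and directly in the second, each coordinate of $\theta$ has the form $\vartheta_{ij}\mathbf 1\{i,j\in S\}$. The number $\vartheta_{ij}$ is known and satisfies $\vartheta_{ij}\sqrt{n_+}\le\mu$.

Multiply entry $(i,j)$ of the Gaussian matrix by $\vartheta_{ij}/\mu$, and add independent noise of variance $1/n_+-\vartheta_{ij}^2/\mu^2$. The result is $\G_{n_+}(0)$ under the null and $\G_{n_+}(\theta)$ under the alternative. We have $n\gg N'^2\log^8n$ and $n\|\theta\|^2=O(k^2)=o(\sqrt n)$. So Corollary~\ref{cor:pca} or~\ref{cor:ising} produces $n$ samples in dimension $N'$. Finally, append $d-N'$ independent null coordinates and apply one uniform permutation to the coordinates of all samples.
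\end{proof}

Both bounds are tight up to a factor $O(\log n)$. The usual test thresholds the largest empirical correlation between $\psi'(X_i)$ and $\psi'(X_j)$, or between two spins. It succeeds at $\beta=Ck\sqrt{\log n/n}$ and at $\beta=C\sqrt{\log n/n}$, respectively.

\section{Discussion, Extensions and Open Problems}\label{sec:disc}

\paragraph{The range of sample sizes is optimal.}
No theorem of this generality holds with far fewer samples than parameters.

\begin{proposition}\label{prop:opt}
Suppose that $n\log D=o(D)$. There is a family with $B^2=D$ and $\sup_\theta\delta_n(P_\theta,\theta)\to0$ for which the following holds. For every constant $K>0$, every Markov kernel from $\G_{Kn}(\theta)$ to $P_\theta^{\otimes n}$ has worst-case total variation error tending to $1$.
\end{proposition}

\begin{proof}
Let $P_0$ be uniform on $[D]\times\{-1,1\}$, and let $\phi(j,b)=\sqrt D\,be_j$. Put $\rho=n^{-1/3}$. For $\tau\in\{-1,1\}^D$, let $\theta=\rho\tau/\sqrt D$, and let $P_\theta$ have density $1+\rho\tau_jb$ relative to $P_0$. Then $\delta_n^2=O(n\rho^4)\to0$.

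For a list $(j_i,b_i)_{i\le n}$, put $u=\sum_ib_ie_{j_i}$. Let $\mathcal E_\tau$ be the event that $\ip\tau u\ge n\rho/2$ and $\|u\|^2\le n^{7/6}$. Under $P_\theta^{\otimes n}$, the variable $\ip\tau u$ has mean $n\rho$ and variance at most $n$, and $\E\|u\|^2\le2n$. So $\mathcal E_\tau$ has probability $1-o(1)$.

Now let $\tau$ be uniform, and let a kernel produce the list from $Y\sim\G_{Kn}(\theta)$. Given $Y$ and the list, the $\tau_j$ are independent with means $\tanh(Kn\rho Y_j/\sqrt D)$. With high probability, all of these means have magnitude at most
\[
Kn\rho^2/D+2\rho\sqrt{Kn\log D/D}=o(\rho).
\]
Since $\|u\|_1\le n$, the conditional mean of $\ip\tau u$ is $o(n\rho)$. Its conditional variance is at most $\|u\|^2$, and $n^{7/6}=o(n^2\rho^2)$. So the average probability of $\mathcal E_\tau$ tends to $0$.
\end{proof}

\paragraph{Lower bounds outside the local regime.}
For exponential families, the direction used for hardness does not require $n\|\theta\|^4\to0$, provided that a logarithmic loss is acceptable.

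\begin{proposition}
Let $\phi$ be $(n,B)$-admissible with $n\ge B^2L$, and let $P_\theta\propto e^tP_0$. Suppose that $\{|t|>1\}$ has probability at most $n^{-2}$ under both $P_0$ and $P_\theta$. There is a polynomial-time map from $\G_{CnL}(\theta)$ to $P_\theta^{\otimes n}$ with total variation error $O(1/n)$.
\end{proposition}

\begin{proof}
Draw $\lceil2e^8n\rceil$ proposals from $P_0$, and measure along $\sqrt L\,\phi(x)$ for each. By Fact~\ref{fact:chernoff}, the total information is less than $CnL\,I_D$ with probability $1-O(1/n)$. Lemma~\ref{lem:bank} then supplies independent variables $z\sim\N(t(x),1/L)$. Accept $x$ with probability $\min\{1,e^{z-1/(2L)-6}\}$.

At a cost of $O(1/n)$, condition all proposals on $|t|\le1$. We have $\E e^{z-1/(2L)}=e^t$, and the contribution of $\{z>6\}$ to this expectation is at most $e^tn^{-8}$. The acceptance probability is therefore $e^{t-6}(1-O(n^{-8}))$. So the accepted points are independent, each with law within $O(n^{-2})$ of $P_\theta$. There are at least $n$ of them with probability $1-O(1/n)$.
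\end{proof}

\subsection{Open Problems}

Our results transfer hardness between models. They do not establish any planted clique conjecture, and they say nothing when $n<D$. The following questions remain.
\begin{itemize}
\item \textbf{Fewer Samples than Parameters:} Proposition~\ref{prop:opt} excludes a general theorem, but particular models have more structure. Is sparse PCA in general noise equivalent to a spiked Wigner model for $d\le n\le d^2$?
\item \textbf{Constant Signal Strength:} Corollary~\ref{cor:tensor} requires $\beta$ to be polynomially small at the computational threshold. Are single-index models with constant $\beta$ as hard as tensor PCA?
\item \textbf{Dependent Data:} Our reductions are sequential and already allow adaptive measurements. Do they extend to Markov chains and to adaptively designed experiments?
\end{itemize}

\end{document}
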